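# Undecidability of LOCC and of Secure Two-party Computability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a given measurement on a bipartite quantum system can be implemented by local operations and classical communication (LOCC). This holds for finitely many rounds, for the closure of LOCC, and for every class in between, even if one party holds a qubit and the other a system of fixed dimension. The same construction shows that it is undecidable whether a randomized two-party function has a perfectly, or statistically, secure protocol against semi-honest parties, even if one input is a single bit. As a further consequence, we obtain a finite set of matrices whose rank-one convex hull is undecidable and not semialgebraic. The proof stores the counters of a machine as probabilities.

## 1. Introduction

Protocols in which two parties act locally and exchange classical messages are basic to both quantum information and cryptography. In quantum information they form the class LOCC. Bennett et al. [BDF+99] discovered that some measurements made of product operators lie outside this class, and telling which measurements lie inside has been a long-standing problem [Coh11, CLM+14]. In cryptography, Kushilevitz [Kus92] and Beaver [Bea89] characterized the deterministic functions that two semi-honest parties can evaluate securely. The corresponding question for randomized functions is a well-known problem of the field [MPR13, DP18].

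Both questions can be answered once the number of rounds is bounded [Coh11, BKMN22]. However, the number of rounds needed can be arbitrarily large even for a fixed input size [BKMN23]. To our knowledge, the decidability of LOCC without such a bound has been open. For perfect security, a general decision procedure was announced in [BKMN25]. Our results show that there can be none, and we discuss this conflict in Section 6.

In this paper, we prove that both problems are undecidable. From a counter machine and an input $n$, we compute a randomized function $F_n$ and a measurement $E_n$. If the machine accepts $n$, then both have exact finite protocols. If it rejects $n$, then the error of every protocol is bounded away from zero, however many rounds it uses. The second party needs only one bit or one qubit, and all other sizes are independent of $n$.

Our starting point is an idea of Mitani, Kobayashi and Tsukada [MKT21]. They showed that a fixpoint logic with only monotone operations and averaging can do arithmetic. A number $n$ is stored as the probability $2^{-n}$ next to its complement, so that the successor is a halving and a comparison is one linear threshold. A protocol is also built from averaging alone, since the belief before a message is the average of the beliefs after it. We therefore store counters in the same way, in Bob's belief about Alice's input.

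Two new difficulties arise. First, Alice may split a stored value into a mixture of other values. We prevent this with a further coordinate $4^{-n}$. Second, the output distribution must be written down before the run of the machine is known. We add a branch of the protocol that makes up whatever the run leaves over.

Section 2 describes protocols by trees of vectors. Section 3 encodes counter machines by polyhedral cones, and Section 4 turns the cones into a randomized function. Section 5 derives the undecidability results. Section 6 reviews earlier work, and Section 7 lists remaining questions.

## 2. Product Functions and Splitting Trees

This section sets up the combinatorial problem that underlies all our results. We then study the case where Bob's input is a bit.

### 2.1 Definitions

Let $X$ and $Y$ be the finite input sets of Alice and Bob. We write $\mathbb R_+$ for the nonnegative reals, $\mathbf 1$ for the all-ones vector, $e_x$ for a unit vector, and $a\otimes b$ for the matrix with entries $a(x)b(y)$. The norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$ are taken entrywise. A *cone* is always convex and contains $0$.

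**Definition 2.1 (Product Functions).** A *product function* with finite output set $Z$ is a family $F=(a_z,b_z)_{z\in Z}$ of nonzero rational vectors $a_z\in\mathbb R_+^X$ and $b_z\in\mathbb R_+^Y$ such that $\sum_z a_z\otimes b_z=\mathbf 1\otimes\mathbf 1$. On inputs $x,y$, it outputs $z$ with probability $F(z\mid x,y)=a_z(x)b_z(y)$.

**Definition 2.2 (Splitting Trees).** A *splitting tree* is a finite tree labeled by pairs in $\mathbb R_+^X\times\mathbb R_+^Y$. The children of each inner node $(a,b)$ are either $(a_i,b)$ with $\sum_i a_i=a$, or $(a,b_i)$ with $\sum_i b_i=b$. We say that Alice or Bob, respectively, splits the node.

A tree with root $(\mathbf 1,\mathbf 1)$ *realizes* $F$ if each leaf $\tau$ has an output $z_\tau$ and a weight $\lambda_\tau\ge0$ such that
$$a_\tau\otimes b_\tau=\lambda_\tau\,a_{z_\tau}\otimes b_{z_\tau},\qquad \sum_{\tau:\,z_\tau=z}\lambda_\tau=1\quad\text{for every }z\in Z.$$

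Intuitively, $a(x)b(y)$ is the probability of reaching a node on inputs $x,y$. In any splitting tree, the matrices $a_\tau\otimes b_\tau$ of the leaves add up to the matrix of the root. This view of protocols is standard; see [BKMN22].

**Definition 2.3 (Obstructions).** A *potential* is a continuous function $\Phi:\mathbb R_+^X\times\mathbb R_+^Y\to\mathbb R_+$ that is sublinear (positively homogeneous and subadditive) in each argument. It is an *obstruction* for $F$ if $\Phi(a_z,b_z)=0$ for every $z$ and $\Phi(\mathbf 1,\mathbf 1)>0$.

An obstruction rules out approximate realizations too. Let $e(a,b)$ be the minimum of $\|a\otimes b-\lambda\,a_z\otimes b_z\|_1$ over $z\in Z$ and $\lambda\ge0$. The *defect* of a tree is $\sum_\tau e(a_\tau,b_\tau)$, summed over its leaves.

**Lemma 2.4.** *If $F$ has an obstruction, then the defects of the splitting trees with root $(\mathbf 1,\mathbf 1)$ have a positive lower bound.*

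*Proof.* Let $\Phi$ be an obstruction and put $\eta=\Phi(\mathbf 1,\mathbf 1)/(2|X||Y|)$. On the compact set of pairs with $\|a\|_1=\|b\|_1=1$, the function $e$ is continuous, and $e=0$ implies $\Phi=0$. So $e$ has a positive lower bound on the part where $\Phi\ge\eta$. By homogeneity, there is $c>0$ such that
$$\Phi(a,b)\le\eta\,\|a\otimes b\|_1+c\,e(a,b)\qquad\text{for all }a,b.$$
Subadditivity gives $\Phi(\mathbf 1,\mathbf 1)\le\sum_\tau\Phi(a_\tau,b_\tau)$, and $\sum_\tau\|a_\tau\otimes b_\tau\|_1=|X||Y|$. Hence the defect is at least $\Phi(\mathbf 1,\mathbf 1)/(2c)$. ∎

### 2.2 Ladders

From now on $Y=\{0,1\}$. Up to scaling, Bob's vector is then a point of an interval. We shall use only finitely many points of this interval at the leaves.

**Definition 2.5 (Ladders).** A *ladder* of height $h$ is a sequence $A_0,\dots,A_h$ of nonempty finite sets of nonzero rational vectors in $\mathbb R_+^X$. We write $K_j$ for the cone generated by $A_j$, and put $\beta_t=(1-t/h,\ t/h)$ for $t\in[0,h]$. The *atoms* at level $j$ are the pairs $(a,\beta_j)$ with $a\in A_j$.

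The *lower cones* $L_0,\dots,L_h$ are the least cones such that
$$K_j\subseteq L_j,\qquad L_i\cap L_k\subseteq L_j\quad(i<j<k).$$
Thus Alice contributes sums and Bob contributes intersections.

**Lemma 2.6.** *If $a\in L_j$, then there is a splitting tree with root $(a,\beta_j)$ in which the matrix of every leaf is a nonnegative multiple of the matrix of an atom.*

*Proof.* The vectors $a$ with this property contain $A_j$. They form a cone, since trees can be scaled and joined by a split of Alice. If $i<j<k$, then $\beta_j=\lambda\beta_i+(1-\lambda)\beta_k$ for some $\lambda\in(0,1)$. So trees for $(a,\beta_i)$ and $(a,\beta_k)$ can be scaled and joined by a split of Bob. ∎

The following example shows that a ladder can iterate a linear map.

**Example 2.7.** Write vectors of $\mathbb R_+^6$ as pairs $(p,q)$ with $p,q\in\mathbb R_+^3$, and let $G=\operatorname{diag}(2,4,8)$. With $u$ ranging over $\mathbb R_+^3$, put
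$$K_0=\{(u,u)\},\quad K_1=\{(0,u)\}+\mathbb R_+(\mathbf 1,\mathbf 1),\quad K_2=\{(u,0)\},\quad K_3=\{(u,Gu)\}.$$
This ladder has 13 atoms. Let $C$ be the cone generated by the vectors $G^n\mathbf 1=2^n(1,2^n,4^n)$ for $n\ge0$. Then $L_0=K_0$, $L_3=K_3$, and
$$L_1=\{(p,q)\mid p\in C,\ q\ge p\},\qquad L_2=\{(p,q)\mid G^{-1}q\in C,\ p\ge G^{-1}q\}.$$
Indeed, these cones satisfy the closure conditions, because $GC\subseteq C$ and $K_0\cap K_3=\{0\}$. Conversely, if $(p,p)\in L_1$, then $(p,Gp)\in L_1\cap L_3\subseteq L_2$, and so $(Gp,Gp)\in L_0\cap L_2\subseteq L_1$.

The cone $C$ has a countable infinity of extreme rays, so $L_1$ is not semialgebraic. Now normalize the atoms to points $(a/\|a\|_1,j)$ of $\mathbb R^5\times\mathbb R$. Their *bi-convex hull* [AH86] is the least set containing them whose sections along both factors are convex. Its section is the normalized $L_j$ at height $j$, and the normalized $L_j\cap L_{j+1}$ between heights $j$ and $j+1$. This hull of 13 points is therefore not semialgebraic. ∎

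We next give a way to construct potentials.

**Lemma 2.8.** *Every ladder has cones $U_0,\dots,U_h\subseteq\mathbb R_+^X$, called its upper cones, with the following properties.*

1. *$U_0=K_0$, $U_h=K_h$, and $U_j=K_j+(U_{j-1}\cap U_{j+1})$ for $0<j<h$.*
2. *If $a\in\mathbb R_+^X\setminus U_j$, then some potential $\Phi$ vanishes on all atoms and satisfies $\Phi(a,\beta_t)>0$ for all $t\in[0,h]$ with $|t-j|<1$.*

*Proof.* Let $d_j(a)$ be the $\ell_1$-distance from $a$ to $K_j$. We define functions $f^r_j:\mathbb R_+^X\to\mathbb R_+$ for $r\ge0$. Put $f_0^r=d_0$ and $f_h^r=d_h$. For $0<j<h$, put $f_j^0=0$ and
$$f_j^{r+1}(a)=\min_{0\le a'\le a}\Big(d_j(a-a')+\tfrac12f^r_{j-1}(a')+\tfrac12f^r_{j+1}(a')\Big).$$
By induction on $r$, these functions are sublinear and continuous, and $f_j^r\le f_j^{r+1}$. For continuity, write $a'$ as the entrywise product of $a$ with a point of the compact set $[0,1]^X$. The choice $a'=0$ shows that $f_j^r$ vanishes on $K_j$. The choice $a'=a$ gives
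$$f_j^r\le f_j^{r+1}\le\tfrac12(f_{j-1}^r+f_{j+1}^r)\qquad(0<j<h).\tag{1}$$

Let $U_j^r$ be the zero set of $f_j^r$, and let $U_j=\bigcap_rU_j^r$. The $U_j^r$ are closed cones that decrease with $r$. For $0<j<h$, they satisfy $U_j^{r+1}=K_j+(U_{j-1}^r\cap U_{j+1}^r)$, which gives $K_j+(U_{j-1}\cap U_{j+1})\subseteq U_j$. For the converse, let $a\in U_j$ and choose $a'_r\in U^r_{j-1}\cap U^r_{j+1}$ with $a-a'_r\in K_j$. Since $0\le a'_r\le a$, a subsequence converges to some $a'$. Then $a'\in U_{j-1}\cap U_{j+1}$ and $a-a'\in K_j$. This proves property 1.

For property 2, choose $r$ with $f_j^r(a)>0$. For each vector $u$, let $g(u,t)$ be the piecewise linear function of $t$ that takes the value $f_i^r(u)$ at each integer $i$. It is convex in $t$ by (1). It is sublinear in $u$, since for fixed $t$ it is a nonnegative combination of the $f_i^r$. Then $\Phi(u,\lambda\beta_t)=\lambda\,g(u,t)$, for $\lambda\ge0$, is the required potential. ∎

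## 3. Encoding Counter Machines by Cones

In this section, we express the steps of a counter machine by a single polyhedral cone. Section 3.1 fixes the machine, and Section 3.2 gives the encoding.

### 3.1 Counter Machines

A *counter machine* has $k$ counters over $\mathbb N$ and a finite set $Q$ of locations. Each location has one of four instructions:

- $\mathsf{inc}(i,q')$: increment counter $i$ and go to $q'$;
- $\mathsf{test}(i,q',q'')$: if counter $i$ is zero, go to $q'$, and otherwise decrement it and go to $q''$;
- $\mathsf{accept}$;
- $\mathsf{reject}$.

On input $n$, the machine starts at a location $q_0$ with counter values $(n,0,\dots,0)$. Counter machines compute all partial recursive functions [Min67], and there are effectively inseparable recursively enumerable sets [Rog67]. This gives the following standard fact.

**Theorem 3.1.** *There is a counter machine $\mathcal M$ with the following property. If a set $S\subseteq\mathbb N$ contains every accepted input and no rejected input, then $S$ is undecidable. If $S$ is moreover recursively enumerable, then it is $\Sigma^0_1$-complete.*

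We fix this machine for the rest of the paper.

### 3.2 The Encoding

We represent a number $n$ by the vector
$$c(n)=(1,\ 2^{-n},\ 4^{-n}).$$
With $D=\operatorname{diag}(1,\frac12,\frac14)$, we have $c(n+1)=D\,c(n)$. Numbers are compared by the linear forms $\ell_j(m,x,y)=y-2\cdot2^{-j}x+4^{-j}m$ for $j\in\mathbb N$. They satisfy
$$\ell_j(c(n))=(2^{-n}-2^{-j})^2,\qquad \ell_{j+1}(Dg)=\tfrac14\,\ell_j(g).\tag{2}$$

Counter values $\vec n=(n_1,\dots,n_k)$ are represented by $c(\vec n)=(1,2^{-n_1},4^{-n_1},\dots,2^{-n_k},4^{-n_k})$. This vector lies in the cone
$$W=\{(m,x_1,y_1,\dots,x_k,y_k)\mid 0\le x_i\le m\text{ and }0\le y_i\le m\text{ for all }i\}.$$
Note that an element of $W$ with $m=0$ is zero. We put $\pi_i(w)=(m,x_i,y_i)$, and write $D_i$ for the map that divides $x_i$ by $2$ and $y_i$ by $4$.

Let $V=(\mathbb R^{2k+1})^Q\times\mathbb R^3$. It has a block for each location and one more block $*$, which is used to check the inequalities $\ell_j\ge0$. We write $[w]_q$ and $[g]_*$ for vectors supported on one block. The *code* of a configuration $(q,\vec n)$ is $[c(\vec n)]_q$, and $v_n$ is the code of the initial configuration on input $n$.

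A *move* is a triple $(v,v',v'')\in V^3$ listed below, where $w\in W$. Intuitively, it reduces the claim $v$ to the two claims $v'$ and $v''$.

| Name | Instruction at $q$ | Move | Condition |
|---|---|---|---|
| inc | $\mathsf{inc}(i,q')$ | $([w]_q,\ [D_iw]_{q'},\ 0)$ | |
| zero | $\mathsf{test}(i,q',q'')$ | $([w]_q,\ [w]_{q'},\ 0)$ | $x_i=y_i=m$ |
| pos | $\mathsf{test}(i,q',q'')$ | $([w]_q,\ [D_i^{-1}w]_{q''},\ [\pi_iw]_*)$ | $2x_i\le m$ |
| acc | $\mathsf{accept}$ | $([w]_q,\ 0,\ 0)$ | |
| base | | $([g]_*,\ 0,\ 0)$ | $g\in\mathbb R_+\,c(0)$ |
| step | | $([Dg]_*,\ [g]_*,\ 0)$ | $g\in\mathbb R_+^3,\ \ell_0(Dg)\ge0$ |

Each row, for each applicable $q$, describes a rational polyhedral cone. Let $R\subseteq V^3$ be the sum of these finitely many cones. It is again rational and polyhedral.

The set of *derivable* vectors is the least set that contains $0$ and is closed under the following rule: if $(v,v',v'')\in R$, the vectors $v',v''$ are derivable, and $\|v'\|_\infty,\|v''\|_\infty\le\|v\|_\infty$, then $v$ is derivable.

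**Lemma 3.2.** *If $\mathcal M$ accepts $n$, then $v_n$ is derivable.*

*Proof.* Every vector $[c(j)]_*$ is derivable by induction on $j$, using base and step together with (2). The code of an accepting configuration is derivable by acc. Going backward along the run, the code of each configuration is derivable by inc, zero or pos. All nonzero vectors used here have norm $1$. ∎

We call a set $C\subseteq V$ *invariant* if for every $v\in C$ there are $v',v''\in C$ with $(v,v',v'')\in R$.

**Lemma 3.3.** *If $\mathcal M$ rejects $n$, then no invariant set contains $v_n$.*

*Proof.* Let $C$ be invariant. We first show by induction on $j$ that
$$\ell_j(v_*)\ge0\qquad\text{for every }v\in C,\tag{3}$$
where $v_*$ is the block $*$ of $v$. Choose $(v,v',v'')\in R$ with $v',v''\in C$. Only base and step contribute to $v_*$, and only step contributes to $v'_*$. Hence $v_*=\lambda c(0)+Dv'_*$ with $\lambda\ge0$ and $\ell_0(Dv'_*)\ge0$. This gives the case $j=0$. The inductive step follows from (2), since $\ell_{j+1}(v_*)\ge\frac14\ell_j(v'_*)$.

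Now suppose that $C$ contains a code $v=[c(\vec n)]_q$, and choose $v',v''$ as before. The first component of every move is nonnegative, and it vanishes only if the whole move does. So only moves of the location $q$ contribute to $(v,v',v'')$. In particular, $q$ is not rejecting. We claim that if $q$ is not accepting either, then $v'$ is the code of the next configuration.

This is immediate for $\mathsf{inc}$. For $\mathsf{test}(i,q',q'')$, we have $c(\vec n)=w+w'$, where $w$ comes from a zero move and $w'$ from a pos move. Let $m,m'$ be their first coordinates, so that $m+m'=1$.

- Case $n_i=0$. Comparing the coordinate $x_i$ gives $1\le m+m'/2$. Hence $m'=0$ and $w'=0$.
- Case $n_i>0$. We have $\pi_iw=m\,c(0)$ and $v''=[\pi_iw']_*$. By (2) and (3),
$$0=\ell_{n_i}(c(n_i))=m\,(1-2^{-n_i})^2+\ell_{n_i}(v''_*)\ \ge\ m\,(1-2^{-n_i})^2.$$
Hence $m=0$ and $w=0$.

In both cases, only the correct branch is taken, which proves the claim. So if $v_n\in C$, then $C$ contains the code of every configuration of the run, and the run does not reject. ∎

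## 4. Undecidability of Realizability

The goal of this section is the following theorem, from which our main results follow.

**Theorem 4.1.** *There are finite sets $X,Z$ and a computable sequence of product functions $F_n$, with input sets $X$ and $\{0,1\}$ and output set $Z$, such that:*

1. *if $\mathcal M$ accepts $n$, then some splitting tree realizes $F_n$;*
2. *if $\mathcal M$ rejects $n$, then $F_n$ has an obstruction.*

Section 4.1 builds a ladder that executes the cone $R$. Section 4.2 makes the total weight on each atom independent of the run.

### 4.1 From Moves to a Ladder

We regard $V^3$ as three registers. The first holds the current claim, and the others hold the two claims to which it is reduced. With $u,w$ ranging over $V$, define
$$N_0=\{(v,\tfrac12v',\tfrac12v'')\mid(v,v',v'')\in R\},$$
$$N_1=\{(0,u,w)\},\qquad N_2=\{(u,0,0)\},\qquad N_3=\{(u,u,0)\},\qquad N_4=\{(u,u,u)\}.$$
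Informally, Alice writes the two new claims at level 1, and level 0 checks them against $R$. Levels 2 to 4 force her to copy each of them into the first register. The factor $\frac12$ keeps the total cost of a run bounded.

These cones contain vectors with negative entries, so we store each entry as a complementary pair, as in [MKT21]. Let $I$ be the set of coordinates of $V^3$, and let $X_0=I\times\{+,-\}$. For $m\in\mathbb R$ and $p\in V^3$, define $\langle m,p\rangle\in\mathbb R^{X_0}$ by
$$\langle m,p\rangle(i,\pm)=m\pm p_i.$$
This is linear in $(m,p)$. The linear map $\delta(a)_i=\frac12\big(a(i,+)-a(i,-)\big)$ recovers $p$.

Choose a finite set $\Gamma_j$ of rational generators of $N_j$ such that $0\in\Gamma_j$ and $\|g\|_\infty\le1$ for all $g\in\Gamma_j$. The *basic ladder* has height $4$ and is given by
$$A_j=\{\langle1,g\rangle\mid g\in\Gamma_j\}.$$
By Carathéodory's theorem, each $p\in N_j$ is a nonnegative combination of linearly independent generators. There are finitely many such sets of generators, so for some integer $\gamma\ge1$ the coefficients always sum to at most $\gamma\|p\|_\infty$. Adding a multiple of $\langle1,0\rangle$, we obtain
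$$\langle m,p\rangle\in K_j\qquad\text{whenever }p\in N_j\text{ and }m\ge\gamma\|p\|_\infty.\tag{4}$$
We put $\kappa=10\gamma$ and $\rho_n=\langle\kappa,(v_n,0,0)\rangle$.

**Lemma 4.2.** *If $\mathcal M$ accepts $n$, then $\rho_n\in L_1$.*

*Proof.* Say that $p\in V^3$ *costs $m$ at level $j$* if $\langle m',p\rangle\in L_j$ for all $m'\ge m$. By (4), adding $p'\in N_j$ at level $j$ raises the cost by at most $\gamma\|p'\|_\infty$. A vector with costs at two levels has the larger of these costs at every level between them.

We show by induction that, for every derivable $v$, the triple $(v,0,0)$ costs $10\gamma\|v\|_\infty$ at level 1. The lemma then follows from Lemma 3.2. The case $v=0$ holds by (4).

Let $v$ be derived from $v',v''$, and put $p=v'/2$, $q=v''/2$ and $\alpha=\gamma\|v\|_\infty$. By the induction hypothesis and scaling, $(p,0,0)$ and $(q,0,0)$ cost $5\alpha$ at level 1. Adding elements of $N_1$, we see that $(p,p,q)$ and $(q,q,q)$ cost $6\alpha$ at level 1. We continue in three steps.

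1. The triple $(q,q,q)$ costs $\alpha$ at level 4, hence $6\alpha$ at level 3. Adding $(p-q,p-q,0)\in N_3$ shows that $(p,p,q)$ costs $7\alpha$ at level 3.
2. Therefore $(p,p,q)$ costs $7\alpha$ at level 2. Adding $(v-p,0,0)\in N_2$ shows that $(v,p,q)$ costs $9\alpha$ at level 2.
3. The triple $(v,p,q)\in N_0$ costs $\alpha$ at level 0, hence $9\alpha$ at level 1. Adding $(0,-p,-q)\in N_1$ shows that $(v,0,0)$ costs $10\alpha$ at level 1. ∎

**Lemma 4.3.** *Let $U_0,\dots,U_4$ be any cones such that $U_0\subseteq K_0$, $U_4\subseteq K_4$, and $U_j\subseteq K_j+(U_{j-1}\cap U_{j+1})$ for $j=1,2,3$. If $\mathcal M$ rejects $n$, then $\rho_n\notin U_1$.*

*Proof.* Put $T_j=\delta(U_j)$. Since $\delta(K_j)=N_j$, we have $T_0\subseteq N_0$, $T_4\subseteq N_4$, and $T_j\subseteq N_j+(T_{j-1}\cap T_{j+1})$ for $j=1,2,3$. Let $C$ be the projection of the cone $T_1$ onto the first register. By Lemma 3.3, it suffices to show that $C$ is invariant.

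We first prove:
$$\text{if }(v,p,q)\in T_2,\text{ then }p\in C\text{ and }(q,q,q)\in T_2.\tag{5}$$
The inclusion for $T_2$ gives $u$ with $(u,p,q)\in T_1\cap T_3$. The inclusion for $T_3$ then gives $w$ with $(u-w,\,p-w,\,q)\in T_2\cap T_4$. As $T_4\subseteq N_4$, we have $u-w=p-w=q$. Hence $(q,q,q)\in T_2$. Also $u=p$, so $(p,p,q)\in T_1$ and $p\in C$.

Now let $v\in C$. The inclusion for $T_1$ gives $p,q$ with $(v,p,q)\in T_0\cap T_2$, so $(v,2p,2q)\in R$. Applying (5) to $(v,p,q)$ and then to $(q,q,q)$ gives $p,q\in C$. Since $C$ is a cone, $2p,2q\in C$. ∎

### 4.2 Fixing the Weights

The tree obtained from Lemmas 4.2 and 2.6 puts weights on the atoms that depend on the run, whereas a product function must prescribe them. To remedy this, we let Bob choose between two branches. In the first, Alice has to perform the simulation. In the second, she has a large reserve, with which she raises every weight to a fixed value.

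Let $Z_0$ be the set of atoms of the basic ladder, and write $z\in Z_0$ as $(a_z,\beta_{j_z})$. The entries of $a_z$ lie in $[0,2]$, and those of $\rho_n$ lie in $[0,2\kappa]$. Let $X=X_0\cup\{\omega,\theta\}$ with two new inputs, and put
$$\sigma=10\kappa|Z_0|,\qquad s=\sigma\sum_{x\in X_0}e_x+|X_0|(9\kappa+\sigma)\,e_\omega,\qquad B=\{e_\omega\}\cup\{e_x+e_\omega\mid x\in X_0\}.$$
The vector $s$ is the reserve. The set $B$ is linearly independent, and it generates the cone of all $a\ge0$ with $a(\theta)=0$ and $a(\omega)\ge\sum_{x\in X_0}a(x)$.

The *extended ladder* is
$$A_0\cup B,\qquad A_1\cup\{s+e_\theta\},\qquad A_2\cup\{e_\theta\},\qquad A_3,\qquad A_4\cup B.$$
Let $Z$ be its set of atoms, again written $(a_z,\beta_{j_z})$. We start from the pair $(\hat\rho_n,\beta_{3/2})$, where $\hat\rho_n=\rho_n+s+e_\theta$. Both vectors are strictly positive.

We now choose weights $w_z$ such that
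$$\sum_{z\in Z}w_z\,a_z\otimes\beta_{j_z}=\hat\rho_n\otimes\beta_{3/2}.\tag{6}$$
Every atom in $Z_0$ gets weight $\kappa/2$, and each of the two atoms involving $\theta$ gets weight $1/2$. Since $\beta_0=(1,0)$ and $\beta_4=(0,1)$, equation (6) then says that for $y=0,1$ the weighted sum of the vectors of $B$ at level $4y$ equals
$$u_y=\beta_{3/2}(y)\,\rho_n+\frac s4-\frac\kappa2\sum_{z\in Z_0}\beta_{j_z}(y)\,a_z.$$
For $x\in X_0$, we have $0<\sigma/4-\kappa|Z_0|\le u_y(x)\le2\kappa+\sigma/4$. Moreover, $u_y(\theta)=0$ and $u_y(\omega)>|X_0|(2\kappa+\sigma/4)$. Hence (6) determines the remaining weights uniquely, and they are positive rationals computable from $n$. We define
$$F_n=\Big(\frac{w_z\,a_z}{\hat\rho_n},\ \frac{\beta_{j_z}}{\beta_{3/2}}\Big)_{z\in Z},$$
with entrywise division. By (6), this is a product function.

*Proof of Theorem 4.1.* Entrywise division by positive vectors preserves splitting trees and potentials. We may therefore work with the root $(\hat\rho_n,\beta_{3/2})$ and the atoms of the extended ladder.

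(1) Suppose that $\mathcal M$ accepts $n$. We need a tree whose leaves put total weight $w_z$ on each atom $z$. Lemmas 4.2 and 2.6 give a tree with root $(\rho_n,\beta_1)$ that puts some total weight $\mu_z\ge0$ on each $z\in Z_0$. Taking $\ell_1$-norms in $\sum_z\mu_z\,a_z\otimes\beta_{j_z}=\rho_n\otimes\beta_1$ gives $\sum_z\mu_z=\kappa$. In particular, $\mu_z\le\kappa$.

Bob first splits $\beta_{3/2}$ into $\frac12\beta_1$ and $\frac12\beta_2$.

- At $(\hat\rho_n,\frac12\beta_1)$, Alice splits off the leaf $s+e_\theta$. From $(\rho_n,\frac12\beta_1)$, the parties follow the tree above. This puts weight $\mu_z/2$ on each $z\in Z_0$.
- At $(\hat\rho_n,\frac12\beta_2)$, Alice splits off the leaf $e_\theta$. Bob then splits $\frac12\beta_2$ into the five vectors $\frac1{10}\beta_j$. At $(\rho_n+s,\frac1{10}\beta_j)$, Alice splits off the leaf $5(\kappa-\mu_z)a_z$ for each $z\in Z_0$ at level $j$. This puts weight $(\kappa-\mu_z)/2$ on $z$. The entries of her remainder on $X_0$ lie in $[0,2\kappa+\sigma]$, so the remainder is in the cone generated by $B$. Bob splits his vector into multiples of $\beta_0$ and $\beta_4$, and Alice splits the remainder into multiples of the vectors in $B$.

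Each $z\in Z_0$ receives total weight $\kappa/2$, and each atom involving $\theta$ receives $1/2$. The leaves add up to the root, so the total weights satisfy (6). By uniqueness, the other atoms also receive their weights $w_z$.

(2) Suppose that $\mathcal M$ rejects $n$. Let $\hat K_j$ and $\hat U_j$ be the generated cones and the upper cones of the extended ladder. Put
$$U_j=\{a\in\hat U_j\mid a(\omega)=a(\theta)=0\}.$$
All vectors involved are nonnegative, and every new atom is positive at $\omega$ or at $\theta$. So, by Lemma 2.8(1), the $U_j$ satisfy the hypothesis of Lemma 4.3. Hence $\rho_n\notin U_1$, which means $\rho_n\notin\hat U_1$.

Assume that $\hat\rho_n\in\hat U_1=\hat K_1+(\hat U_0\cap\hat U_2)$. Vectors in $\hat U_0=\hat K_0$ vanish at $\theta$, and $s+e_\theta$ is the only generator of $\hat K_1$ that does not. This generator must therefore occur with coefficient exactly $1$. Removing it gives $\rho_n\in\hat K_1+(\hat U_0\cap\hat U_2)=\hat U_1$, a contradiction.

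Thus $\hat\rho_n\notin\hat U_1$. Lemma 2.8(2) gives a potential that vanishes on all atoms and is positive at $(\hat\rho_n,\beta_{3/2})$. ∎

## 5. Consequences

We apply the construction to quantum measurements in Section 5.1, to secure computation in Section 5.2, and to hulls of matrices in Section 5.3.

### 5.1 LOCC

A *measurement* on $\mathbb C^X\otimes\mathbb C^Y$ is a finite family $(E_o)_o$ of positive semidefinite operators that sum to the identity. A *finite LOCC protocol* is a finite tree. At each inner node, one party applies a local measurement, given by one Kraus operator for each child, and announces the result. Each leaf is labeled by an outcome $o$.

If $M$ and $M'$ are the products of Alice's and of Bob's Kraus operators along the path to a node, we label the node by $(A,B)=(M^\dagger M,\,M'^\dagger M')$. The protocol *implements* the measurement whose operator for $o$ is the sum of $A_\tau\otimes B_\tau$ over the leaves $\tau$ labeled $o$.

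We write $\mathrm{LOCC}_{\mathbb N}$ for the set of measurements implemented in this way, and $\overline{\mathrm{LOCC}}$ for its closure. The class of measurements implementable with unboundedly many rounds lies between the two [CLM+14].

For a product function $F$ and signs $s\in\{\pm1\}^X$, $t\in\{\pm1\}^Y$, put
$$|\psi_{z,s,t}\rangle=\Big(\sum_xs_x\sqrt{a_z(x)}\,|x\rangle\Big)\otimes\Big(\sum_yt_y\sqrt{b_z(y)}\,|y\rangle\Big),\qquad E^F_{z,s,t}=2^{-|X|-|Y|}\,|\psi_{z,s,t}\rangle\langle\psi_{z,s,t}|.$$
Summing over $s$ and $t$ gives the diagonal operator with diagonal $a_z\otimes b_z$. So $E^F$ is a measurement made of rank-one product operators. Its entries are signed square roots of rationals, and it is specified by $F$.

**Lemma 5.1.** *If a splitting tree realizes $F$, then $E^F\in\mathrm{LOCC}_{\mathbb N}$. If $F$ has an obstruction, then $E^F\notin\overline{\mathrm{LOCC}}$.*

*Proof.* Take a tree that realizes $F$. Where Alice splits $a$ into the $a_i$, she uses the diagonal Kraus operators with entries $\sqrt{a_i(x)/a(x)}$. If $a(x)=0$, the entry is $1$ for the first child and $0$ for the others. Bob does the same. At a leaf $\tau$, the accumulated operator is diagonal, with entries $\sqrt{\lambda_\tau\,a_{z_\tau}(x)\,b_{z_\tau}(y)}$.

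Alice then performs the measurement $(2^{-|X|}|s\rangle\langle s|)_s$, where $|s\rangle=\sum_xs_x|x\rangle$, and Bob measures $t$ in the same way. They output $(z_\tau,s,t)$. This branch contributes $\lambda_\tau E^F_{z_\tau,s,t}$, so the protocol implements $E^F$.

For the second statement, let a finite protocol implement $E'$ with $\sum_o\|E'_o-E^F_o\|_{\rm tr}\le\varepsilon$, in trace norm. At a node of Alice, the matrices $A$ of the children sum to that of the node, and likewise for Bob. Hence the diagonals $(a,b)$ of the labels $(A,B)$ form a splitting tree with root $(\mathbf 1,\mathbf 1)$. We bound its defect.

Let $P_o$ be the projection onto the range of $E_o^F$, and let $P_o^\perp$ be its complement. For a leaf $\tau$ labeled $o=(z,s,t)$, put $H_\tau=A_\tau\otimes B_\tau$ and $\varepsilon_\tau=\operatorname{tr}(P_o^\perp H_\tau)$. Then
$$\sum_\tau\varepsilon_\tau=\sum_o\operatorname{tr}\big(P_o^\perp(E'_o-E^F_o)\big)\le\varepsilon.$$
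The Cauchy–Schwarz inequality gives $\|P_oH_\tau P_o^\perp\|_{\rm tr}\le\sqrt{\varepsilon_\tau\operatorname{tr}H_\tau}$. Since $\varepsilon_\tau\le\operatorname{tr}H_\tau$, it follows that
$$\|H_\tau-P_oH_\tau P_o\|_{\rm tr}\le3\sqrt{\varepsilon_\tau\operatorname{tr}H_\tau}.$$
The diagonal of $H_\tau$ is $a_\tau\otimes b_\tau$. As $P_o$ has rank one, the diagonal of $P_oH_\tau P_o$ is a nonnegative multiple of $a_z\otimes b_z$. The $\ell_1$-norm of a diagonal is at most the trace norm, so the defect is at most
$$3\sum_\tau\sqrt{\varepsilon_\tau\operatorname{tr}H_\tau}\le3\sqrt{\varepsilon|X||Y|}.$$
By Lemma 2.4, $\varepsilon$ cannot be arbitrarily small. ∎

**Theorem 5.2 (Undecidability of LOCC).** *There is a dimension $d$ with the following property. For every class $\mathcal C$ with $\mathrm{LOCC}_{\mathbb N}\subseteq\mathcal C\subseteq\overline{\mathrm{LOCC}}$, it is undecidable whether a given measurement on $\mathbb C^d\otimes\mathbb C^2$ belongs to $\mathcal C$. This holds even for a fixed number of outcomes and for rank-one product operators. For $\mathcal C=\mathrm{LOCC}_{\mathbb N}$, the problem is $\Sigma^0_1$-complete.*

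*Proof.* Let $E_n=E^{F_n}$. By Theorem 4.1 and Lemma 5.1, the set $\{n\mid E_n\in\mathcal C\}$ contains every accepted input and no rejected input. So Theorem 3.1 applies.

For a fixed labeled tree and fixed local dimensions, the existence of suitable Kraus operators is a first-order statement over the reals, which is decidable [Tar51]. Hence membership in $\mathrm{LOCC}_{\mathbb N}$ is recursively enumerable, and the last claim also follows from Theorem 3.1. ∎

### 5.2 Secure Computation

A *classical protocol* is a finite tree. At each inner node, one party chooses a child at random, with probabilities that depend on its own input. Each leaf $\tau$, called a *transcript*, has a common output $z_\tau$. Let $P(\tau\mid x,y)$ be the probability of $\tau$ on inputs $x,y$.

**Definition 5.3 (Semi-honest Security).** A protocol for $F$ is *$\varepsilon$-secure* if there are distributions $S_A(\cdot\mid x,z)$ and $S_B(\cdot\mid y,z)$ on the transcripts with output $z$ such that, for all $x,y$, each of the quantities
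$$\varepsilon_A(\tau,x,y)=\big|P(\tau\mid x,y)-F(z_\tau\mid x,y)\,S_A(\tau\mid x,z_\tau)\big|,$$
$$\varepsilon_B(\tau,x,y)=\big|P(\tau\mid x,y)-F(z_\tau\mid x,y)\,S_B(\tau\mid y,z_\tau)\big|$$
has sum at most $\varepsilon$ over $\tau$. The function $F$ is *perfectly securely computable* if it has a $0$-secure protocol. It is *statistically securely computable* if it has an $\varepsilon$-secure protocol for every $\varepsilon>0$.

This is the usual simulation-based definition in a normal form. If the parties instead compute their outputs privately, we append Alice's output to the transcript. A party's private coins can always be simulated from its input and the transcript.

**Theorem 5.4 (Undecidability of Secure Computability).** *There are finite sets $X,Z$ such that, for randomized functions from $X\times\{0,1\}$ to $Z$ with rational probabilities, perfect secure computability is $\Sigma^0_1$-complete and statistical secure computability is undecidable. No decidable class contains all perfectly securely computable functions and only statistically securely computable ones.*

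*Proof.* Suppose that a splitting tree realizes a product function $F$. Where Alice splits $a$ into the $a_i$, let her choose child $i$ with probability $a_i(x)/a(x)$, and arbitrarily if $a(x)=0$. Let Bob do the same. Then $P(\tau\mid x,y)=\lambda_\tau F(z_\tau\mid x,y)$, so the protocol is $0$-secure with $S_A=S_B=\lambda_\tau$.

Conversely, take an $\varepsilon$-secure protocol for $F$. Label each node by $(a,b)$, where $a(x)$ is the product of Alice's probabilities along the path on input $x$, and $b$ is defined likewise for Bob. This is a splitting tree with root $(\mathbf 1,\mathbf 1)$, and $P(\tau\mid x,y)=a_\tau(x)b_\tau(y)$.

Let $p$ be the least positive value of $F$. For each $z$, fix $y_z$ with $b_z(y_z)>0$. For a leaf $\tau$ with output $z$, put $\lambda_\tau=S_B(\tau\mid y_z,z)$. If $a_z(x)>0$, then $F(z\mid x,y_z)\ge p$, and so
$$|S_A(\tau\mid x,z)-\lambda_\tau|\le\frac{\varepsilon_A(\tau,x,y_z)+\varepsilon_B(\tau,x,y_z)}p.$$
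If $a_z(x)=0$, then $F(z\mid x,y)=0$ for all $y$. In both cases,
$$|P(\tau\mid x,y)-\lambda_\tau F(z\mid x,y)|\le\varepsilon_A(\tau,x,y)+\frac1p\sum_{y'\in Y}\big(\varepsilon_A(\tau,x,y')+\varepsilon_B(\tau,x,y')\big).$$
Summing over $\tau,x,y$ bounds the defect by $|X||Y|(1+2|Y|/p)\,\varepsilon$. By Lemma 2.4, a function with an obstruction is not statistically securely computable.

Thus $F_n$ is perfectly securely computable if $\mathcal M$ accepts $n$, and not even statistically so if $\mathcal M$ rejects $n$. Perfect secure computability is recursively enumerable by [Tar51], as before. Theorem 3.1 now gives all the claims. ∎

**Remark 5.5.** The existence of a perfectly secure protocol with a given number of rounds is decidable [BKMN22]. So no computable function of the description of $F$ bounds the number of rounds needed, even for these fixed input and output sets.

### 5.3 Rank-one Convex Hulls

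Let $\mathcal K$ be a finite set of matrices. Its *lamination hull* $\mathcal K^{lc}$ is the least superset of $\mathcal K$ that contains the segment between any two of its elements whose difference has rank one. A function is *rank-one convex* if it is convex along all such segments in its domain. The *rank-one convex hull* $\mathcal K^{rc}$ consists of the matrices $M$ such that $f(M)\le\max_{\mathcal K}f$ for every rank-one convex $f$ on the whole space. We have $\mathcal K^{lc}\subseteq\mathcal K^{rc}\subseteq\operatorname{conv}\mathcal K$.

We use an extension lemma of Müller and Šverák [MŠ03, Section 2]: a rank-one convex function on an open set containing $\mathcal K^{rc}$ agrees, near $\mathcal K^{rc}$, with a rank-one convex function on the whole space.

**Theorem 5.6.** *There is a finite set $\mathcal K$ of rational matrices with two rows such that membership of a rational matrix in $\mathcal K^{lc}$, and in $\mathcal K^{rc}$, is undecidable. Neither hull is semialgebraic.*

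*Proof.* For a row vector $p\in\mathbb R^I$ and $t\in\mathbb R$, let
$$M(p,t)=\begin{pmatrix}p&0\\0&t\end{pmatrix}.$$
It has rank at most one exactly when $p=0$ or $t=0$. Put $\mathcal K=\{M(g,j)\mid 0\le j\le4,\ g\in\Gamma_j\}$ and $M_n=M((v_n,0,0)/\kappa,\,1)$.

The sets $\{m\langle1,p\rangle\mid m\ge0,\ M(p,j)\in\mathcal K^{lc}\}$ are cones that satisfy the closure conditions for the lower cones of the basic ladder. So if $\mathcal M$ accepts $n$, then $M_n\in\mathcal K^{lc}$ by Lemma 4.2.

Suppose that $\mathcal M$ rejects $n$. Lemmas 4.3 and 2.8 give a potential $\Phi$ that vanishes on the basic atoms and is positive at $(\rho_n,\beta_1)$. The function $\varphi(M(p,t))=\Phi(\langle1,p\rangle,\beta_t)$ is defined on the box $\|p\|_\infty\le1$, $0\le t\le4$. It is continuous and convex in each of $p$ and $t$. It vanishes on $\mathcal K$, and $\varphi(M_n)>0$.

Given $\eta>0$, dilate the box slightly and mollify. This gives a smooth $\psi$ near the box that is convex in each of $p$ and $t$ and is within $\eta$ of $\varphi$ on the box. Let $\Pi$ be the orthogonal projection onto the matrices $M(p,t)$. Following Šverák [Šve92], put
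$$f_r(M)=\psi(\Pi M)+\eta|M|^2+r\,|M-\Pi M|^2,$$
where $|\cdot|$ is the Euclidean norm.

For large $r$, this function is rank-one convex on a small compact convex neighborhood of the box. Otherwise, for arbitrarily large $r$, its second derivative is negative at some point in some unit rank-one direction $H_r$. This forces $H_r-\Pi H_r\to0$. In the limit along a subsequence, $\psi$ has second derivative at most $-2\eta$ in a rank-one direction of the form $M(p,t)$, which is impossible.

If $M_n\in\mathcal K^{rc}$, then the extension lemma gives $f_r(M_n)\le\max_{\mathcal K}f_r$. Hence $\varphi(M_n)\le\eta\,(2+\max_{M\in\mathcal K}|M|^2)$ for every $\eta>0$, a contradiction. So $M_n\notin\mathcal K^{rc}$, and undecidability follows from Theorem 3.1.

Finally, $M_n$ is a polynomial function of $2^{-n}$. A semialgebraic set would therefore contain $M_n$ for a finite or cofinite set of $n$, again contradicting Theorem 3.1. ∎

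## 6. Related Work

As explained in Section 1, our encoding comes from Mitani et al. [MKT21], who used the pair $(2^{-n},1-2^{-n})$ to prove hardness of model checking for a probabilistic higher-order fixpoint logic. They attribute the representation $2^{-n}$ to Kobayashi et al. [KDG19]. Placing codes in strictly convex position to prevent mixing is also a known device. Monniaux [Mon19, Mon26] studied polyhedral invariants by such means, and Chodil and Kučera [CK24] used them for the satisfiability of PCTL. Our contribution is to execute such an encoding using only the splits of a two-party protocol, and to make the output distribution independent of the run.

For LOCC, Cohen [Coh11] gave a procedure that finds a protocol for a separable measurement when a finite one exists. Theorem 5.2 shows that no procedure can also halt on all negative instances. Chitambar et al. [CLM+14] studied the differences between finite-round LOCC, unbounded-round LOCC and the closure. Our theorem applies to all three. Kleinmann et al. [KKB11] gave a necessary condition for asymptotically perfect state discrimination. By Theorem 5.2, no effectively checkable condition characterizes the closure for general measurements.

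For secure computation, Data and Prabhakaran [DP18] characterized the randomized functions with ternary output that have secure protocols, and those with two-round protocols. Basu, Khorasgani, Maji and Nguyen [BKMN22, BKMN23] related the problem to lamination hulls, decided it for bounded rounds, and showed that the number of rounds is unbounded.

In [BKMN25], the same authors announced a decision procedure for arbitrary functions, based on the semialgebraicity of such hulls. That statement is incompatible with Theorem 5.4. Example 2.7 shows, independently of Sections 3 and 4, that the bi-convex hull of a finite set need not be semialgebraic. We describe [BKMN25] from memory. We also recall, but have not verified, that a later version restricts the theorem to one-dimensional factors. This corresponds to one-bit inputs for both parties, a case that our results do not contradict.

Bi-convex hulls were introduced by Aumann and Hart [AH86]. Algorithms for functional hulls are known for separate convexity in the coordinate directions [MP98] and for finitely many directions in the plane [FM09]. The interpolation between levels in Lemma 2.8 is in the spirit of the grid method of [MP98]. Theorem 5.6 shows that exact algorithms do not extend to rank-one convexity in general.

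## 7. Conclusion

We have proved that it is undecidable whether a measurement can be implemented by LOCC, and whether a randomized two-party function is securely computable. Both results cover exact finite protocols as well as limits of protocols, and one party needs only a qubit or a bit. The construction also yields a finite set of matrices with an undecidable rank-one convex hull.

The size of Alice's system is fixed but large, since it depends on the machine of Theorem 3.1. We have not determined the least size at which undecidability begins. In particular, we leave open the case of two qubits, and that of rank-one convex hulls of $2\times2$ matrices.

## References

[AH86] R. J. Aumann and S. Hart. Bi-convexity and bi-martingales. *Israel J. Math.* 54, 1986.

[BDF+99] C. H. Bennett, D. P. DiVincenzo, C. A. Fuchs, T. Mor, E. Rains, P. W. Shor, J. A. Smolin and W. K. Wootters. Quantum nonlocality without entanglement. *Phys. Rev. A* 59, 1999.

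[Bea89] D. Beaver. Perfect privacy for two-party protocols. *DIMACS Workshop on Distributed Computing and Cryptography*, 1989.

[BKMN22] S. Basu, H. A. Khorasgani, H. K. Maji and H. H. Nguyen. Geometry of secure two-party computation. *FOCS*, 2022.

[BKMN23] S. Basu, H. A. Khorasgani, H. K. Maji and H. H. Nguyen. Randomized functions with high round complexity. *TCC*, 2023.

[BKMN25] S. Basu, H. A. Khorasgani, H. K. Maji and H. H. Nguyen. Solving linear inequalities over the space of convex sets & its applications to cryptography and hydrodynamics. *FOCS*, 2025.

[CK24] M. Chodil and A. Kučera. The finite satisfiability problem for PCTL is undecidable. *LICS*, 2024.

[CLM+14] E. Chitambar, D. Leung, L. Mančinska, M. Ozols and A. Winter. Everything you always wanted to know about LOCC (but were afraid to ask). *Commun. Math. Phys.* 328, 2014.

[Coh11] S. M. Cohen. When a quantum measurement can be implemented locally, and when it cannot. *Phys. Rev. A* 84, 2011.

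[DP18] D. Data and M. Prabhakaran. Towards characterizing securely computable two-party randomized functions. *PKC*, 2018.

[FM09] V. Franěk and J. Matoušek. Computing D-convex hulls in the plane. *Comput. Geom.* 42, 2009.

[KDG19] N. Kobayashi, U. Dal Lago and C. Grellois. On the termination problem for probabilistic higher-order recursive programs. *LICS*, 2019.

[KKB11] M. Kleinmann, H. Kampermann and D. Bruß. Asymptotically perfect discrimination in the local-operation-and-classical-communication paradigm. *Phys. Rev. A* 84, 2011.

[Kus92] E. Kushilevitz. Privacy and communication complexity. *SIAM J. Discrete Math.* 5, 1992.

[Min67] M. Minsky. *Computation: Finite and Infinite Machines*. Prentice-Hall, 1967.

[MKT21] Y. Mitani, N. Kobayashi and T. Tsukada. A probabilistic higher-order fixpoint logic. *Log. Methods Comput. Sci.* 17(4), 2021.

[Mon19] D. Monniaux. On the decidability of the existence of polyhedral invariants in transition systems. *Acta Informatica* 56, 2019.

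[Mon26] D. Monniaux. The existence of polyhedral invariants is undecidable for linear systems. arXiv:2609.31146, 2026.

[MP98] J. Matoušek and P. Plecháč. On functional separately convex hulls. *Discrete Comput. Geom.* 19, 1998.

[MPR13] H. K. Maji, M. Prabhakaran and M. Rosulek. Complexity of multi-party computation functionalities. In *Secure Multi-Party Computation*, IOS Press, 2013.

[MŠ03] S. Müller and V. Šverák. Convex integration for Lipschitz mappings and counterexamples to regularity. *Ann. of Math.* 157, 2003.

[Rog67] H. Rogers. *Theory of Recursive Functions and Effective Computability*. McGraw-Hill, 1967.

[Šve92] V. Šverák. Rank-one convexity does not imply quasiconvexity. *Proc. Roy. Soc. Edinburgh A* 120, 1992.

[Tar51] A. Tarski. *A Decision Method for Elementary Algebra and Geometry*. University of California Press, 1951.
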